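\documentclass[11pt,leqno,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}[theorem]
\renewcommand{\thecorollary}{\thetheorem\alph{corollary}}
\newcommand{\disp}[2]{\begin{equation}\label{#1}\parbox[t]{0.85\textwidth}{#2}\end{equation}}
\newcommand{\II}{{\cal I}}
\begin{document}

\begin{center}
{\LARGE\bf Free groups, vortices, and disjoint paths in\\[2mm] directed graphs with an excluded minor}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\small{\bf Abstract.}
For each fixed $k$ and each fixed graph $H$, we find $k$ vertex-disjoint directed paths between given pairs of vertices, if they exist, in time $n^{O(\log^5n)}$ in any $n$-vertex directed graph whose underlying graph has no $H$ minor. Schrijver's polynomial-time algorithm for directed graphs on a fixed surface thus has a quasi-polynomial counterpart on every proper minor-closed class. The same holds for rooted trees with a fixed number of terminals. On the other hand, if one may prescribe which arcs each path can use, as one may on surfaces, then a single vortex makes the problem NP-complete for $k=3$.

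The main tool is a rerouting theorem for directed paths on a surface with vortices. It rests on a reversibility property of recurrent families of signed intervals, expressed as an identity in a free group.
}

\section{Introduction}

Our subject is the {\em $k$ disjoint paths problem} for directed graphs:
\disp{prob}{given: a directed graph $D=(V,A)$ and distinct vertices $r_1,s_1,\ldots,r_k,s_k$ (the {\em terminals});\\
find: pairwise vertex-disjoint directed paths $P_1,\ldots,P_k$, with $P_i$ leading from $r_i$ to $s_i$.}

For undirected graphs and fixed $k$ there is a polynomial-time algorithm (Robertson and Seymour [13]), but \eqref{prob} is NP-complete already for $k=2$ (Fortune, Hopcroft, and Wyllie [5]). Schrijver [16] solved \eqref{prob} in polynomial time for planar $D$ and fixed $k$. In [17] he extended this to any fixed orientable surface, to rooted trees, to terminals lying on a fixed number of faces, and to prescribed sets $A_i$ of arcs available to $P_i$. The extension to all compact surfaces, for fixed $k$, is stated in [18]. Cygan, Marx, Pilipczuk, and Pilipczuk [1] proved that the planar problem is fixed-parameter tractable. Polynomial time for fixed $k$ is also known for bounded directed tree-width (Johnson, Robertson, Seymour, and Thomas [9]), a condition that already fails in the plane.

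We replace the surface by an arbitrary excluded minor. With $n:=|V|$, the result (Theorem \ref{main}) is:
\disp{res}{for each fixed $k$ and each fixed graph $H$, problem \eqref{prob} is solvable in time $n^{O(\log^5n)}$ if the underlying graph of $D$ has no $H$ minor.}
As far as we know, NP-completeness had not been ruled out for such graphs. By \eqref{res}, the class of all graphs is the only minor-closed class on which \eqref{prob} is NP-complete for some fixed $k$, unless all of NP is solvable in quasi-polynomial time.

The result carries over to rooted trees. It does not carry over to prescribed arc sets $A_i$, which we show to make the problem NP-complete (Theorem \ref{hard}). We fix the number of terminals, not the number of faces covering them, and our bound is not polynomial. We could neither prove nor disprove that polynomial time is attainable in \eqref{res}; see Section \ref{last}.

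By the graph minor structure theorem, the case to be handled is that of a surface with a few {\em vortices}. A solution may pass through a vortex arbitrarily often and cross itself there, so the homology types that are enumerated in [17] are no longer polynomial in number. We therefore reroute the solution until it meets certain curves only a few times, and then cut along these curves.

Several ideas are borrowed. Describing disjoint paths by words in a free group is due to Schrijver [16]. Deleting irrelevant vertices, and repeating a permutation of paths until it becomes the identity, come from the theory of undirected linkages [13], [15], [11]. Measuring a curve by how often the arcs crossing it change direction is the notion of alternation in [1], where an irrelevant vertex theorem for planar directed graphs is proved. Proposition \ref{route} is a form of a theorem of Ding, Schrijver, and Seymour [4]. The main new difficulty is that a directed crossing inside a vortex cannot be undone by traversing it backwards. Section \ref{words} shows that suitable crossings can nevertheless be undone by other ones.

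\section{Directed graphs, surfaces, and vortices}

\subsection{Nearly embedded directed graphs}

Paths are directed, and `disjoint' means vertex-disjoint. A {\em solution} of \eqref{prob} is identified with the union $L$ of its paths. Surfaces are compact and connected, orientable or not. Their boundary components are called {\em cuffs}.

We say that $D$ is {\em $d$-nearly embedded} in a surface $S$ if $D$ is the union of a graph $D_0$ embedded in $S$, meeting the boundary only in vertices, and of pairwise disjoint graphs, one for each cuff, called {\em vortices}. The vortex of a cuff has in common with $D_0$ precisely the vertices $u_1,\ldots,u_m$ on that cuff, taken in cyclic order. It has a path-decomposition into {\em bags} $X_1,\ldots,X_m$ with $u_i\in X_i$ and $|X_i|\leq d$.

Until Section \ref{minor} we fix $k$, $d$, and $S$. All constants depend on these only. After increasing $d$ and adding at most $2k$ cuffs, we can assume:
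\disp{norm}{(i) the terminals belong to vortices and not to $D_0$;\\
(ii) each vertex on a cuff is incident with at most one arc of $D_0$;\\
(iii) $S$ is triangulated, with the same vertices as $D_0$, and each arc of $D_0$ is an edge not lying on a cuff.}
Indeed, make a small hole touching each terminal in the interior of $S$. Next, subdivide the arcs of $D_0$ at each cuff vertex $u_i$, and move $u_i$ into the vortex. The subdividing vertices become cuff vertices, each added to its own copy of $X_i$. Finally triangulate, subdividing arcs and adding isolated vertices where needed.

So $S$ has a nonempty boundary. The {\em cells} are the vertices, open edges, and open triangles. Here we let $n$ be the number of cells plus $|V|$, which is polynomial in the original size.

Put $w:=2d+2k$. Then:
\disp{vor}{for each interval $I$ of a cuff, at most $w$ disjoint paths in the vortex connect $I$ with a terminal or with a cuff vertex outside $I$.}
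For if $u_a$ and $u_b$ are the extreme vertices of $I$, each path of the latter kind meets $X_a\cup X_b$.

Curves are piecewise linear and meet the edges in finitely many points. A curve is {\em one-way} if, apart from its end points, it avoids the vertices and the cuffs, is transversal to the edges, and is crossed by arcs only from left to right, or only from right to left. (Left and right are chosen continuously along the curve.) The {\em cost} of a curve is the least number of one-way curves of which it is the concatenation.

\subsection{Discs}

The components of the intersection of a solution with a disc are called {\em strands}.

\begin{proposition}\label{flow}
Let $L$ be a solution and let $\Delta\subseteq S$ be a disc whose strands connect boundary points of $\Delta$. Suppose that, in each interval of the boundary, the numbers of strands starting and ending there differ by at most $m$. Then a curve in $\Delta$ that $L$ crosses in one direction only is crossed at most $m$ times.
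\end{proposition}

\begin{proof}
Assign integers to the components of $\Delta\setminus L$ so that the value on the left of each strand exceeds the value on its right by 1. Each component meets the boundary, so any two values differ by at most $m$. Along the curve the values are monotone.
\end{proof}

Now let a directed graph be embedded in a disc $\Delta$, each vertex on the boundary having degree one. Let $(a_i,b_i)$ be disjoint, noncrossing pairs of boundary vertices. Consider a curve $C$ in $\Delta$ connecting two boundary points that are not vertices. The pairs separated by these two points are linearly ordered. If pair $i$ is separated, call an arc crossing $C$ {\em usable for $i$} if it goes from left to right while $a_i$ is to the left of $C$, or from right to left while $a_i$ is to the right.

We call $C$ {\em blocking} if $C=C_1\cdots C_m$ with $m\geq1$, and there are separated pairs $i_1,\ldots,i_m$, in this order, such that
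\disp{block}{for each $j$, the curve $C_j$ meets no vertex and no arc usable for $i_j$, apart from its end points.}
We include a proof of the following form of the theorem in [4].

\begin{proposition}\label{route}
If there is no blocking curve, there are disjoint $a_i-b_i$ paths.
\end{proposition}

\begin{proof}
Fix a boundary point that is not a vertex, and let $J_i$ be the open boundary interval between $a_i$ and $b_i$ that avoids it. Let $U_i$ be the set of end points of the curves $C_1\cdots C_m$ that start in $J_{i_1}$ and satisfy \eqref{block}, for some chain $J_{i_1}\subset\cdots\subset J_{i_m}=J_i$. Here usability is defined as if the curve were to end outside $J_i$. So $U_i$ is a union of closed faces and contains $J_i$.

As there is no blocking curve, $U_i$ contains no boundary interval outside $J_i$. For the same reason $U_h\cap U_i=\emptyset$ if $J_h\cap J_i=\emptyset$: otherwise join the two curves.

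An arc having $U_i$ on precisely one side cannot be crossed by extending $C_m$, so it is usable for $i$. Hence these arcs form a unit flow from $a_i$ to $b_i$, and they contain an $a_i-b_i$ path $Q_i\subseteq U_i$. If $J_h\subset J_i$, then each face touching $U_h$ belongs to $U_i$, so $Q_i$ avoids $U_h$. Hence the $Q_i$ are disjoint.
\end{proof}

\subsection{Blocks}\label{blocks}

Let $L$ be a solution. Let $\Gamma$ be a disc or a simple nonclosed curve in the interior of $S$, in general position. Removing the interior of the disc, or cutting along the curve, gives a surface $S'$ with one new cuff. The components of $L\cap S'$ that meet the new cuff are called {\em segments}. Their {\em ends} on the new cuff divide it into {\em gaps}.

Cut $S'$ along the segments. A resulting region is a {\em bigon} or a {\em quadrilateral} if it is a disc with one or two segment sides, respectively. A {\em block} is a maximal sequence of consecutive ends such that the gaps between them lie in quadrilaterals.

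The segments of a block run in parallel. If they lead to an old cuff, we have a {\em vortex block}. Otherwise the block is {\em returning}, and its segments match it monotonically with another block. (It is not matched with itself, since then an end or a gap would be opposite to itself.)

Call a sequence of consecutive ends {\em shallow} if, in each interval $I$ of it, all but at most $w$ ends are joined to other ends in $I$ by subpaths of $L$ internally avoiding $\Gamma$.

\begin{proposition}\label{few}
If there are $b$ bigons, there are $O(b+1)$ blocks. Each vortex block is shallow.
\end{proposition}

\begin{proof}
Let $a(R)\geq1$ be the number of segment sides of region $R$. Then
\[\sum_R\left(\chi(R)-\tfrac12a(R)\right)=\chi(S'),\]
where $\chi$ is the Euler characteristic. A bigon contributes $\frac12$, a quadrilateral contributes 0, and any other region at most $-\frac16a(R)$. As $R$ contains at most $a(R)$ gaps, at most $4b-6\chi(S')$ gaps lie outside the quadrilaterals.

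Let $I$ be an interval of a vortex block. The quadrilaterals between its ends form a strip that meets an old cuff in an interval. Follow $L$ away from an end in $I$. We stay in the strip and the vortex until we reach another end in $I$, a terminal, or a cuff vertex outside the strip. By \eqref{vor}, the last two cases occur for at most $w$ ends.
\end{proof}

\section{Intervals and words}\label{words}

Let $G$ be the free group generated by $g_1,\ldots,g_k$. The elements $g_i$ and $g_i^{-1}$ are {\em symbols}, of {\em sign} $+$ and $-$ respectively.

Let $\II$ be a family of real intervals of bounded length, with integer end points, such that each integer is an end point of precisely one interval. Each interval has a sign. We assume that $\II$ is {\em recurrent}: for each bounded set $W$ there are arbitrarily large integers $s$ such that translation by $s$ maps the intervals meeting $W$ onto those meeting $W+s$, preserving signs.

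A {\em clique} is a set $T$ of intervals with a common point, and its {\em core} is their intersection. To {\em mark} $T$ is to assign to each of its intervals a symbol of the same sign. Then $\lambda(T)$ denotes the word of these symbols in order of increasing left end, and $\rho(T)$ the word in order of decreasing right end. If we write each symbol at the left end of its interval and its inverse at the right end, we read the word $\lambda(T)\rho(T)^{-1}$. For certain cliques, the inverse of this word is a product of words of the same kind.

\begin{proposition}\label{rev}
Let $R$ be the set of intervals containing a noninteger point, where the point is chosen so that $|R|$ is minimum. For each marking of $R$ there are marked cliques $T_1,\ldots,T_m$ such that
\[\lambda(T_1)\rho(T_1)^{-1}\cdots\lambda(T_m)\rho(T_m)^{-1}=\rho(R)\lambda(R)^{-1}\quad\mbox{in }G.\]
\end{proposition}

\begin{proof}
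We may assume $r:=|R|\geq2$.

I. A {\em $j$-stack} is a clique of size $j$ that includes every interval containing its core. So $R$ is an $r$-stack. For a $j$-stack $U$ with $j\geq2$, let $U^-$ arise by deleting the interval with the largest left end, and $U^+$ by deleting the interval with the smallest right end. Both are $(j-1)$-stacks.

The cores of two distinct $j$-stacks are not nested, so the $j$-stacks are ordered from left to right. We claim:
\disp{succ}{if $1\leq j<r$ and $T'$ is the $j$-stack following the $j$-stack $T$, then there is a $(j+1)$-stack $U$ with $U^-=T$ and $U^+=T'$.}
Let $[x,y]$ be the core of $T$. At least $r$ intervals contain $y+\frac12$, so some of them are not in $T$. These have their left ends between $x$ and $y$, as $T$ is a stack. Let $I$ be the one with the smallest left end, $x'$ say. Then $U:=T\cup\{I\}$ is a stack with core $[x',y]$ and $U^-=T$. The core of $U^+$ starts at $x'$.

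Suppose the core of a $j$-stack starts at a point $x''$ with $x<x''<x'$. This core extends beyond $y$, not being contained in $[x,y]$. So the interval with left end $x''$ contradicts the choice of $I$. Hence $U^+=T'$, proving \eqref{succ}.

II. In this part we retain only the signs of words. A {\em move} replaces a word $\lambda(T)v$ by $\rho(T)v$, for some clique $T$. Call $\lambda(T)$ and $\rho(T)$ {\em $j$-words} if $T$ is a $j$-stack. The {\em weight} of a word or a clique is its number of plus signs. We show by induction on $j\leq r$:
\disp{moves}{any $j$-word can be changed by moves into any $j$-word of the same weight.}
This is trivial for $j=1$. For $j\geq2$, note that $\lambda(U)$ starts with $\lambda(U^-)$ and $\rho(U)$ starts with $\rho(U^+)$. So the two words are $ue$ and $u'e'$, where $u$ and $u'$ are $(j-1)$-words and $e$ and $e'$ are signs. If $e=e'$, apply induction to $u$ and $u'$.

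Otherwise the weights $a$ of $u$ and $a'$ of $u'$ differ by 1. By recurrence, some $(j-1)$-stack of weight $a$ precedes one of weight $a'$. By \eqref{succ}, the weights of consecutive stacks differ by at most 1. Hence some stack of weight $a$ is immediately followed by one of weight $a'$. Let $U$ be the $j$-stack given by \eqref{succ} for these two. Comparing weights gives $\lambda(U)=\lambda(U^-)e$ and $\rho(U)=\rho(U^+)e'$. By induction we can change $ue$ into $\lambda(U)$. One move gives $\rho(U)$, and by induction this can be changed into $u'e'$. This proves \eqref{moves}.

III. Thus there is a sequence of moves that starts with $\lambda(R)\to\rho(R)$ and leads back to the signs of $\lambda(R)$. Each move permutes the $r$ positions. Repeat the sequence until the total permutation is the identity, and omit the very first move. Applied to words of symbols, the remaining moves give
\[\rho(R)=u_0,\ u_1,\ \ldots,\ u_m=\lambda(R),\]
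with $u_{i-1}=\lambda(T_i)v_i$ and $u_i=\rho(T_i)v_i$ for suitably marked cliques $T_i$. Then $\lambda(T_i)\rho(T_i)^{-1}=u_{i-1}u_i^{-1}$, and the product of these elements is $u_0u_m^{-1}$.
\end{proof}

\section{Rerouting}

Let $L=P_1\cup\cdots\cup P_k$ be a solution. A {\em rectangle} is a disc $\Delta$ in the interior of $S$, in general position, whose strands are parallel. We picture them as running vertically. So there are {\em top} and {\em bottom} ends, top and bottom gaps, and two lateral gaps. A {\em link} is a component of $L\setminus\Delta$ with both ends on $\Delta$. Any set of consecutive strands determines a {\em subrectangle}.

Give each component of $L\setminus\Delta$ the {\em label} $g_i$ if it is part of $P_i$. At each end write the label of its component if the strand is directed downwards, and the inverse of this label otherwise. Reading from left to right gives a {\em top word} and a {\em bottom word}, which are equal.

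We call $\Delta$ {\em reducible} if the links can be relabelled with elements of $\{1,g_1,\ldots,g_k\}$, at least one link getting label 1, so that the top and bottom words are equal in $G$. Equivalently, the {\em cyclic word} equals 1. This word is read around $\Delta$, with exponent $+1$ where $L$ enters and $-1$ where it leaves.

If a subrectangle is reducible, so is $\Delta$: its relabelling induces one of $\Delta$, in which each of the other strands has the same label at both ends. If a link joins two neighbouring ends, then $\Delta$ is reducible, by giving this link label 1. (The two ends are on the same side, since $L$ contains no circuit.) So by Proposition \ref{few}:
\disp{const}{there is a constant $c_0$ such that an irreducible rectangle has at most $c_0$ blocks, even after splitting them at the lateral gaps.}

\begin{proposition}\label{caseV}
There is a constant $N_1$ such that each rectangle with at least $N_1$ strands, whose top and bottom are both shallow, is reducible.
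\end{proposition}

\begin{proof}
Suppose there are arbitrarily large counterexamples. In each, number the strands from left to right. At most $2w$ strands have an end that is not linked to an end on the same side. The links joining two top ends can be viewed as intervals, and each gap is covered by at most $w$ of them. So they can be distributed over $w+1$ {\em tracks}, each consisting of disjoint intervals. Do the same at the bottom.

For each of the other strands record its symbol and, for both of its ends, the track and whether it is the left or right end of its interval. This gives arbitrarily long words over a finite alphabet. By compactness and Birkhoff's recurrence theorem (see [6]), there is a two-way infinite word $\omega$ each of whose finite factors occurs in a counterexample and recurs in $\omega$ with bounded gaps.

The tracks in $\omega$ define a top family and a bottom family of intervals, both as in Section \ref{words}. Each interval is marked by the symbol at its left end, and its right end carries the inverse symbol. Choose noninteger points $x$ and $y$ covered by a minimum number of top and bottom intervals, respectively. Choose a large $s$ such that translation by $s$ preserves $\omega$ on a wide window containing $x$ and $y$.

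Let $R$ be the set of top intervals containing $x$. Their right ends spell $\rho(R)^{-1}$, and the left ends of the top intervals containing $x+s$ spell $\lambda(R)$. Let $T_1,\ldots,T_m$ be as in Proposition \ref{rev}. If $s$ is large enough, we can find translates of $T_1,\ldots,T_m$ between these two groups of ends, in this order and not overlapping. Label them according to their markings, and give label 1 to all other top intervals contained in $(x,x+s)$. For large $s$ there are such other intervals. The part of the top word between $x$ and $x+s$ becomes
\[\rho(R)^{-1}\cdot\rho(R)\lambda(R)^{-1}\cdot\lambda(R)=1.\]
In the same way we make the part of the bottom word between $y$ and $y+s$ equal to 1.

By the choice of $s$, deleting the positions between $x$ and $x+s$ from the original word gives the same result as deleting those between $y$ and $y+s$. So the new top and bottom words are equal in $G$. Only a finite factor of $\omega$ was involved. Hence one of the counterexamples is reducible, a contradiction.
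\end{proof}

\begin{proposition}\label{red}
There is a constant $N$ such that each rectangle with at least $N$ strands is reducible.
\end{proposition}

\begin{proof}
Suppose there are arbitrarily large irreducible rectangles.

I. We first show that in each of them at most $c_0^2N_1$ ends lie in vortex blocks. Otherwise, by \eqref{const}, there is a subrectangle $\Delta'$ with $c_0N_1$ strands, whose top ends (say) all lie in one vortex block. So its top is shallow. As $\Delta'$ is irreducible, some set $I$ of $N_1$ consecutive bottom ends lies in one block of $\Delta'$. Let $\Delta''$ be the subrectangle determined by $I$. Its top is shallow, and we show that its bottom is shallow too, contradicting Proposition \ref{caseV}.

This is clear if the block is a vortex block. If it is returning, it matches $I$ monotonically with an interval $J$ of ends of $\Delta'$ disjoint from $I$. These are bottom ends, since the segments at the top lead to a cuff. From $J$ the paths continue along the strands of $\Delta'$ to consecutive top ends, and these form a shallow sequence. So $I$ is shallow with respect to $\Delta''$.

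II. The {\em type} of an irreducible rectangle records the cyclic order of its blocks, the symbols in its vortex blocks, the pairing of its returning blocks, and for each pair whether the matching preserves or reverses the order. By I and \eqref{const} there are finitely many types. The cyclic word is determined by the type together with one word for each pair of returning blocks.

By Higman's lemma [8], any infinite sequence of tuples of words over a finite alphabet, with a fixed number of components, has two terms such that the earlier is componentwise a subsequence of the later. So there are two irreducible rectangles of the same type, the second having more strands, such that the words of the first are subsequences of those of the second. In the second, give label 1 to the returning segments outside these subsequences. Its cyclic word becomes that of the first, which equals 1. This is a contradiction.
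\end{proof}

From now on $N\geq2$ is as in Proposition \ref{red}.

\begin{theorem}\label{reroute}
Let $\Delta$ be a rectangle with $N$ strands. Then at least one of the following holds:
\begin{itemize}
\item[\rm(i)] some curve in $\Delta$ of cost at most $N$ connects a top gap with a bottom gap;
\item[\rm(ii)] there is a solution $L'$ with $L'\setminus\Delta\subseteq L$ that omits a link.
\end{itemize}
\end{theorem}

\begin{proof}
Relabel the links according to Proposition \ref{red}. Cancelling the cyclic word gives a noncrossing matching of the ends with label different from 1. Each pair consists of an entering and a leaving end with the same label. Subdivide the arcs where they cross the boundary of $\Delta$.

Suppose the pairs can be connected by disjoint paths in $\Delta$. For each $i$, take the paths and the components of $L\setminus\Delta$ with label $g_i$. Together they form an $r_i-s_i$ path and possibly some circuits. This gives (ii).

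Otherwise Proposition \ref{route} gives a blocking curve $C=C_1\cdots C_m$, for pairs $i_1,\ldots,i_m$. Its cost is at most $m\leq N$. So if (i) fails, we may assume by symmetry that $C$ has no end point in a bottom gap. Then each pair $i_j$ has precisely one end among the top ends between the end points of $C$. The strands at these $m$ ends are crossed by $C$ in order. Where $C$ first passes beyond the $j$th of them, it meets a vertex or an arc usable for $i_j$. By \eqref{block} and induction on $j$, this does not happen before the end of $C_j$. For $j=m$ this is impossible.
\end{proof}

\section{Curves of low cost}

\subsection{Deep triangles}

Put $t:=(2N+2)\lceil\log_2(n+1)\rceil+1$. Let $o$ be a point of an open triangle $T$, and let $\delta(X)$ be the least cost of a curve from $o$ to $X$. The {\em ball} $B:=\{x\mid\delta(x)\leq t\}$ is a union of closed triangles. Call $T$ {\em deep} if $B$ avoids the cuffs and each closed curve in $B$ is contractible in $S$. The ball can be found by a search through oriented triangles, and deepness can be tested in polynomial time.

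\begin{theorem}\label{deep}
If $T$ is deep and there is a solution, then some solution avoids the vertices of $T$.
\end{theorem}

\begin{proof}
The boundary curves of a regular neighbourhood of $B$ bound discs in $S$. As $S$ is not closed, one of these discs contains $B$. Call it $\Delta$. We may take it in general position, and $\delta>t$ on its boundary.

The {\em far side} of a strand $Q$ of $\Delta$ is the closure of the component of $\Delta\setminus Q$ not containing $o$. The other strands in the far side are the {\em descendants} of $Q$, and those with maximal far sides are its {\em children}. Choose a solution $L$ with the fewest strands and, subject to this, with the smallest total area of the far sides. We first show:
\disp{child}{if $\delta(Q)<t$, then $Q$ has a child $Q'$ with $\delta(Q')\leq\delta(Q)+1$.}
Choose $z\in Q$ with $\delta(z)=\delta(Q)$. Consider the one-way curves that start at $z$, stay in the far side, and are crossed by arcs only in the direction opposite to that of $Q$ at $z$. Their end points form a union $U$ of closed faces of $D_0$, which avoids the boundary of $\Delta$. If $U$ meets a descendant of $Q$, it meets a child, and we have \eqref{child}.

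Otherwise, delete from $Q$ the arcs bordering $U$, and add the other arcs that have $U$ on precisely one side. As in Proposition \ref{route}, this gives a unit flow between the ends of $Q$. It lies in $Q\cup U$ and avoids $z$. Replacing $Q$ by a path in this flow gives a solution in which one far side is smaller and the others are unchanged. This contradiction proves \eqref{child}.

Next we show:
\disp{branch}{if $\delta(Q)\leq t-2N-2$, then $Q$ has two descendants with disjoint far sides, each with $\delta\leq\delta(Q)+2N+2$.}
By \eqref{child} there are strands $Q=Q_1,Q_2,\ldots,Q_{N+1}$, each a child of the previous one, with $\delta(Q_{N+1})\leq\delta(Q)+N$. The remaining children of $Q_1,\ldots,Q_{N-1}$ will be called {\em side strands}. Take the part of $\Delta$ between $Q_1$ and $Q_N$, and remove the far sides of the side strands. Move its boundary slightly outwards along $Q_1$ and $Q_N$, and slightly inwards elsewhere. This gives a rectangle with $N$ strands.

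Each link of this rectangle crosses the boundary of $\Delta$. So Theorem \ref{reroute}(ii) would decrease the number of strands of $\Delta$, and hence (i) holds. Extend the curve in (i) slightly, so that each of its end points is on a side strand or on the boundary of $\Delta$. The resulting curve $C$ has cost at most $N+2$. Together with the side strands on which it ends, it separates $o$ from $Q_{N+1}$ in $\Delta$.

A cheapest curve from $o$ to $Q_{N+1}$ stays in $\Delta$, so it meets $C$ or one of these side strands. Hence a side strand or a boundary point of $\Delta$ has $\delta\leq\delta(Q)+2N+2\leq t$. The latter is impossible. This side strand and $Q_{N+1}$ prove \eqref{branch}.

If $L$ contains a vertex of $T$, some strand has $\delta\leq1$. Iterating \eqref{branch} gives more than $n$ strands meeting $B$. Each of them contains a vertex, which is impossible.
\end{proof}

As long as a vertex of a deep triangle is incident with an arc, we delete this arc. (It remains an edge of the triangulation.) By Theorem \ref{deep} this preserves solvability. Put $c:=2t+4=O(\log n)$. Afterwards:
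\disp{cheap}{each point of $S$ is the starting point of a curve of cost at most $c$ that ends on a cuff or is closed and noncontractible.}
Indeed, from any point we can reach, without crossing arcs, a triangle that touches an arc or a cuff. This triangle is not deep. If its ball avoids the cuffs, choose a curve of cost at most $t$ from $o$ to each triangle of the ball. The fundamental group of the ball is generated by closed curves composed of two of these and a connection through a common vertex. One of them is noncontractible, and its cost is at most $2t+2$.

We assume \eqref{cheap} from now on.

\subsection{Anchors}

A solution may cross the curves in \eqref{cheap} very often, for instance by spiralling. We next find curves for which this does not happen.

A {\em piece} is a nonempty connected subcomplex $K$ of the triangulation. A cell of $K$ is {\em exposed} if it lies on a cuff or in the boundary of a cell not in $K$. An {\em anchor} of a point $x\in K$ is a curve in $K$ that starts at $x$, visits each vertex and open triangle at most once (apart from its last visit), and ends either in an exposed cell or by closing a loop that is noncontractible in $S$.

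Any curve from $x$ that reaches an exposed cell, or is closed and noncontractible, can be shortened to an anchor. Follow it, and stop at the first exposed cell. At a return to a vertex or triangle, delete the loop if it is contractible, and otherwise close it and stop. This increases neither the cost nor the number of crossings with a solution, as contractible loops preserve left and right. By \eqref{cheap}, each $x\in K$ has an anchor of cost at most $c$.

\begin{proposition}\label{anchor}
Let $K$ be a piece, $x\in K$, and $L$ a solution. Then there are a solution $L'$, all of whose arcs outside $K$ belong to $L$, and an anchor of $x$ of cost $O(c)$ that crosses $L'$ only $O(c^2)$ times.
\end{proposition}

\begin{proof}
Call a solution {\em admissible} if its arcs outside $K$ belong to $L$. We may assume that $x$ is not in an exposed cell. Let $C$ be an anchor of $x$ of cost at most $c$. Shorten $C$ slightly and push it into general position, obtaining a simple curve $\tilde C$ in the interior of $S$. Near a point where two one-way parts of $C$ meet, a solution crosses $\tilde C$ at most twice. So for each solution, $\tilde C$ splits into $O(c)$ {\em parts}, each crossed in one direction only.

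Put $M:=M_0c^2$, where $M_0$ is a large integer constant. If some admissible solution crosses $\tilde C$ fewer than $M$ times, we are done. Otherwise choose an admissible $L'$ whose $M$th crossing comes as late as possible. Let $\gamma$ be the initial portion of $\tilde C$ up to just beyond this crossing. Each admissible solution crosses $\gamma$ at least $M$ times.

Apply Section \ref{blocks} to $L'$ and $\gamma$. The gap of a bigon lies between an entering and a leaving end, so it contains an end point of one of the parts. Hence there are $O(c)$ bigons and $O(c)$ blocks. Call a returning block {\em trivial} if its segments cut off discs from $S'$, that is, if they form contractible closed curves with portions of $\gamma$. We claim:
\disp{river}{some nontrivial returning block has at least $N$ ends.}
Suppose not. Let $\Delta$ be a thin neighbourhood of the union of $\gamma$ and the discs cut off by the trivial blocks. Then $\Delta$ is a disc. The points where $L'$ crosses its boundary correspond, in cyclic order, to the ends in the other blocks. In any interval of such a block, the numbers of entering and leaving ends differ by at most $\max\{N,w\}$, since vortex blocks are shallow. By Proposition \ref{flow}, each part of $\gamma$ is crossed $O(c)$ times. So $M=O(c^2)$, with a constant independent of $M_0$. For large $M_0$ this is a contradiction, proving \eqref{river}.

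The quadrilaterals between $N$ consecutive segments of this block, slightly widened and shortened, form a rectangle disjoint from $\gamma$. Each of its links crosses $\gamma$. Apply Theorem \ref{reroute} to the subgraph $D'$ of $D$ formed by $L'$ and the arcs in $K$. Alternative (ii) would give an admissible solution crossing $\gamma$ fewer than $M$ times. So there is a curve $\eta$ through the rectangle, from top to bottom, of cost at most $N$ with respect to $D'$. By Proposition \ref{flow}, it crosses $L'$ only $O(N^2)$ times.

Now go from $x$ along $C$ to the top of the rectangle, follow $\eta$, and return along $C$. This closed curve is noncontractible, as the block is nontrivial. It has cost $O(c)$ with respect to $D'$, and it crosses $L'$ only $O(M)$ times. Until it meets an exposed cell it stays in $K$, where $D'$ and $D$ agree. Shortening it gives the required anchor.
\end{proof}

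\section{The algorithm}

\subsection{Atoms}

The anchors in Proposition \ref{anchor} depend on the unknown solution. We use homology to cover them by sets from a list of polynomial length.

Orient all edges, the arcs keeping their directions. Choose paths or circuits $Y_1,\ldots,Y_b$ in the triangulation, viewed as integer chains, that generate $H_1(S,\partial S;\mathbb Z)$, with $b=O(1)$. Let $C$ be a one-way curve between two open triangles, with left and right chosen so that arcs cross it from left to right. For each edge $e$, let $z_C(e)$ be the number of times $e$ crosses $C$ from left to right, minus the number of times from right to left.

The {\em signature} of $C$ consists of its first and last triangles, the orientations induced on them by left and right, and the numbers $\langle z_C,Y_i\rangle$. If $C$ and $C'$ have the same signature, then $z_C-z_{C'}$ vanishes on the boundaries of triangles, on the cuffs, and on the $Y_i$. So it vanishes on each relative cycle, in particular on $L\cap S$ for each solution $L$. Therefore:
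\disp{sig}{one-way curves with the same signature cross a solution equally often.}

An {\em atom} of a piece $K$ is either a single cell of $K$, or the set of all cells met by those one-way curves in $K$ that have a given signature and cross at most $n$ edges. Atoms are connected. There are polynomially many of them, and they can be listed in polynomial time by dynamic programming over the signature and the number of edges crossed.

A {\em step} on $K$ selects some atoms. It removes their cells from $K$, together with all cells having one of these in their boundary. It {\em cuts} the arcs among the removed edges. For each removed edge $u_iu_j$ of a cuff, it also cuts all remaining vortex arcs incident with $X_i\cup X_j$.

Each component $K'$ of what is left is a new piece. Let $D_{K'}$ consist of the arcs in $K'$ and the uncut vortex arcs inside bags $X_i$ with $u_i\in K'$. The graphs $D_{K'}$ are disjoint. For if a vertex is incident with an uncut vortex arc, then the $u_i$ whose bags contain it form an interval of the cuff in which no edge has been removed.

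Let $C$ be a curve in $K$ of cost $a$ that crosses at most $n$ edges and crosses a solution $L$ at most $m$ times. Split it at these crossings and between its one-way parts. Take the cells at the splitting points and end points as atoms, and cover each remaining portion by the atom of its signature. By \eqref{sig}, atoms of the latter kind contain no arc of $L$. Removing a single cell cuts $O(1)$ arcs of $L$. Hence:
\disp{cover}{the cells met by $C$ are covered by $O(a+m)$ atoms that have a connected union and cut $O(a+m)$ arcs of $L$.}

\subsection{Nearly embedded directed graphs}

A {\em schedule} is a rooted tree of steps. The first step acts on the whole triangulation, and each piece produced is subjected to a further step, until nothing is left. At that point all arcs have been cut.

\begin{proposition}\label{sched}
If there is a solution, then there are a solution $L$ and a schedule of depth $O(\log n)$ in which each step selects $O(\log^4n)$ atoms and cuts $O(\log^4n)$ arcs of $L$.
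\end{proposition}

\begin{proof}
We treat the pieces one at a time. While treating $K$ we may change the solution, but it gains arcs only inside $K$. So bounds obtained for earlier steps remain valid.

Let $S_K$ be the surface obtained by thickening each cell of $K$ to a handle. Put $\mu(K):=g-\chi(S_K)+1$, where $g$ is the Euler genus of $S_K$. Then $\mu(K)\geq0$, with equality precisely if $S_K$ is a disc.

I. Suppose $S_K$ is not a disc. Then there is a curve in $S_K$, with end points on the boundary, that cannot be deformed into the boundary while fixing these points. Choose such a curve $P$ for which the number $\ell(K)$ of visits to handles is minimum. So $\ell(K)=O(n)$. Let $x$ be a point of the cell visited in the middle. Apply Proposition \ref{anchor} to $x$, and cover the anchor as in \eqref{cover}. This step selects $O(c^2)$ atoms and cuts $O(c^2)$ arcs of the new solution. For each resulting piece $K'$ we claim:
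\disp{prog}{either $\mu(K')<\mu(K)$, or $\mu(K')=\mu(K)$ and $\ell(K')\leq\frac12\ell(K)$.}

Shrink $S_{K'}$ slightly, so that it lies in the interior of $S_K$. The removed cells form a connected set containing an anchor. Hence each component of $S_K\setminus S_{K'}$ contains a boundary curve of $S_K$ or a noncontractible closed curve, and none is a disc. So $\chi(S_{K'})\geq\chi(S_K)$, while the genus does not increase.

If $\mu(K')=\mu(K)$, both quantities are unchanged. Then each component is an annulus between a boundary curve of $S_{K'}$ and one of $S_K$. So some portion of $P$ traverses $S_{K'}$ and cannot be deformed into its boundary, since otherwise $P$ could be deformed into these annuli. This portion avoids the handle of $x$, which proves \eqref{prog}.

Thus, along each branch of the schedule, after $O(\log n)$ steps we reach a piece $K_0$ for which $S_{K_0}$ is a disc.

II. Regard $S_{K_0}$ as a thin neighbourhood of $K_0$ in $S$. The current solution enters and leaves it through arcs cut earlier on this branch, and through intervals of cuffs. These intervals are whole cuffs or are delimited by removed edges. By I, there are $O(\log^3n)$ such arcs and intervals. In any interval of a cuff, the numbers of entrances and exits differ by at most $w$, by \eqref{vor}. So Proposition \ref{flow} gives:
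\disp{load}{each one-way curve in $K_0$ crosses the solution $O(\log^3n)$ times.}
We do not change the solution while treating $K_0$ and its subpieces.

Let $K\subseteq K_0$ be a piece with $S_K$ a disc. By \eqref{cheap}, each cell of $K$ is joined to an exposed cell by a curve in $K$ of cost at most $c$. Form the planar graph whose vertices are the cells of $K$, two being adjacent if they are incident, together with a root adjacent to the exposed cells.

Grow a spanning tree in rounds, starting with the root and its neighbours. In each round, first add all cells incident with cells already present, and do this twice. Next add all cells reachable from present triangles by one-way curves crossed from left to right. Then do the same for right to left. After $c+1$ rounds all cells are present. Each path to the root consists of $O(c)$ single cells and $O(c)$ one-way curves.

By the fundamental cycle lemma of Lipton and Tarjan [12], any spanning tree of a planar graph with vertex weights has two paths to the root whose deletion leaves components of at most $\frac23$ of the total weight. Give weight 1 to each cell, and cover these two paths by atoms. By \eqref{cover} and \eqref{load}, this step selects $O(\log^4n)$ atoms and cuts $O(\log^4n)$ arcs of the solution. Each resulting piece has at most $\frac23$ of the cells of $K$. It again thickens to a disc, as all removed cells are connected to exposed ones. So $O(\log n)$ further levels suffice.
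\end{proof}

\begin{theorem}\label{near}
For fixed $k$, $d$, and $S$, problem \eqref{prob} can be decided in time $n^{O(\log^5n)}$ for directed graphs given with a $d$-near embedding in $S$.
\end{theorem}

\begin{proof}
Establish \eqref{norm} and \eqref{cheap}. Let $q=O(\log^4n)$ bound the numbers of atoms and arcs in Proposition \ref{sched}. We use a recursion whose depth is limited to the bound in that proposition. Its input is a piece $K$ and a list of pairs to be connected by disjoint paths in $D_K$. A pair may consist of one vertex taken twice.

Try each step with at most $q$ atoms, each set of at most $q$ cut arcs, and each way of distributing these arcs over the paths and ordering them. Such a choice leaves a new list of pairs, to be connected without using cut arcs. Discard the choice if two pairs share a vertex, or if some pair of distinct vertices does not lie in a single $D_{K'}$. Otherwise recurse on each new piece $K'$, with the pairs lying in $D_{K'}$. Accept if, for some choice, all these calls accept.

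Acceptance implies that the paths exist. If there is a solution, then Proposition \ref{sched} provides accepting choices. The lists have length $O(\log^5n)$, so each call makes $n^{O(q)}$ further calls. The total time is $n^{O(q\log n)}$.
\end{proof}

\subsection{Excluded minors}\label{minor}

We use the structure theorem of Robertson and Seymour [14], in the form given by Diestel, Kawarabayashi, M\"uller, and Wollan [3, Theorem 4]. The decomposition can be found in polynomial time for fixed $H$ (Demaine, Hajiaghayi, and Kawarabayashi [2]; Grohe, Kawarabayashi, and Reed [7]). The {\em torso} of a part of a tree-decomposition is the subgraph it induces, with its intersections with neighbouring parts made into cliques.
\disp{struct}{For each graph $H$ there is an $\alpha$ such that each graph with no $H$ minor has a rooted tree-decomposition $(V_\tau)$, with sets $Z_\tau\subseteq V_\tau$ of size at most $\alpha$, satisfying:\\
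(i) the torso of $V_\tau$, minus $Z_\tau$, is $\alpha$-nearly embedded in a surface of Euler genus at most $\alpha$ with at most $\alpha$ cuffs;\\
(ii) if $\sigma$ is a child of $\tau$, then $V_\sigma\cap V_\tau\subseteq Z_\sigma$, and $(V_\sigma\cap V_\tau)\setminus Z_\tau$ lies in a bag of a vortex or is a clique of size at most 3 in the embedded graph.}

\begin{theorem}\label{main}
For each fixed $k$ and each fixed graph $H$, problem \eqref{prob} is solvable in time $n^{O(\log^5n)}$ for $n$-vertex directed graphs whose underlying graph has no $H$ minor.
\end{theorem}

\begin{proof}
It suffices to decide whether a solution exists. We then find one by deleting arcs for as long as solvability is preserved. Apply \eqref{struct}, and add the terminals to all $V_\tau$ and $Z_\tau$, increasing $\alpha$ accordingly.

A {\em pattern} on a set $Y$ is a set of ordered pairs of distinct elements, no two having the same first or the same second element. The {\em folio} of a directed graph on $Y$ is the set of patterns that can be realized by internally disjoint paths with no inner vertex in $Y$. If a subgraph meets the rest of a graph only in $Y$, we can replace it by any graph with the same folio on $Y$. This does not change the folio of the whole graph on any set that avoids the replaced vertices. For $|Y|\leq2\alpha$ there are finitely many folios, and we fix a {\em representative} graph for each one that occurs.

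Let $D_\tau$ be the subgraph induced by the parts at and below $\tau$. Let $Y_\tau$ be the intersection of $V_\tau$ with its parent, or the set of terminals if $\tau$ is the root. Working upwards, we compute the folio of $D_\tau$ on $Y_\tau\subseteq Z_\tau$. At the root this decides the problem.

Replace $D_\sigma$ by its representative, for each child $\sigma$ of $\tau$. Merge the representatives attached to one bag $X$, one at a time, into a single representative on $X\cup Z_\tau$, and add its new vertices to $X$. The bags still have bounded size. Call the other representatives {\em small}, and call their vertices outside $V_\tau$ {\em interior}.

To test a pattern on $Y_\tau$, guess the arcs of the paths that are incident with $Z_\tau$. These arcs meet the interiors of a bounded number of small representatives. Guess also the arcs of the paths incident with these interiors, and the order of all guessed arcs along the paths. There are polynomially many possibilities. Delete $Z_\tau$ and these interiors. It remains to connect a bounded number of pairs by disjoint paths, and no end of a pair is an interior vertex. (For a pair consisting of a single vertex, we just delete the arcs at that vertex.)

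Each remaining small representative is attached to at most three vertices. Replace it by the arcs $(u,v)$ for which it contains a $u-v$ path all of whose inner vertices are interior. Two such arcs from one representative share a vertex, so they cannot be used by different paths. Hence disjoint paths in the new graph give disjoint walks in the old one, and solvability is unchanged. The new arcs can be drawn along edges of the torso. So the graph is nearly embedded, with bounded parameters, and Theorem \ref{near} applies.
\end{proof}

\begin{corollary}
For each fixed $m$ and $H$, the following is solvable in time $n^{O(\log^5n)}$: given a directed graph with no $H$ minor, and pairs $(r_i,S_i)$ with $\sum_i(1+|S_i|)\leq m$, find disjoint rooted trees $T_i$ such that $T_i$ has root $r_i$ and covers $S_i$.
\end{corollary}

\begin{proof}
We may assume that all leaves of $T_i$ are in $S_i$. Then the roots, the vertices of the $S_i$, and the branch vertices are incident with $O(m)$ arcs of the trees. Guess these arcs and the way in which the trees connect them. What remains is an instance of \eqref{prob} with $O(m)$ pairs.
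\end{proof}

\section{Prescribed arcs and polynomial time}\label{last}

On a surface one can require that $P_i$ use only arcs from a given set $A_i$ [17]. Our rerouting changes the labels of links and moves paths freely inside a rectangle, so it does not respect such sets. This limitation lies in the problem itself.

\begin{theorem}\label{hard}
Problem \eqref{prob} with prescribed arc sets $A_1,\ldots,A_k$ is NP-complete for $k=3$, even for directed graphs that are $11$-nearly embedded in a disc.
\end{theorem}

\begin{proof}
Consider an instance of satisfiability with variables $x_1,\ldots,x_m$ and clauses numbered $1,\ldots,p$. In the disc we place $4m$ {\em columns}. Column $h$ has vertices $v_{h,0},\ldots,v_{h,p}$. It is directed from $v_{h,0}$ to $v_{h,p}$ if $h\equiv1,2\pmod4$, and the other way otherwise.

Between columns $h$ and $h+1$ we place vertices $y_{h,1},\ldots,y_{h,p}$. Connect $v_{h,j-1}$ and $v_{h,j}$, in the direction of the column, by a path of length two through $y_{h-1,j}$ and by one through $y_{h,j}$, as far as these vertices exist. These arcs are put in $A_1$ and $A_2$ if $h$ is odd, and in $A_3$ if $h$ is even. If $x_i$ occurs in clause $j$, put the {\em direct} arc $(v_{4i-3,j-1},v_{4i-3,j})$ in $A_1$. If its negation occurs, put this arc in $A_2$.

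The vertices $v_{h,0}$ and $v_{h,p}$ lie on the cuff. The vortex has further vertices $b_1,\ldots,b_m$ and $e^\nu_0,\ldots,e^\nu_m$ for $\nu=1,2$. For each $i$ and $\nu$, put the arcs
\[(e^\nu_{i-1},b_i),\ (b_i,e^\nu_i),\ (e^\nu_{i-1},v_{4i-3,0}),\ (v_{4i-3,p},v_{4i-1,p}),\ (v_{4i-1,0},e^\nu_i)\]
in $A_\nu$. Put $(v_{4i-2,p},v_{4i,p})$ and, for $i<m$, $(v_{4i,0},v_{4i+2,0})$ in $A_3$. Grouping the columns in fours gives bags of size at most 11. The terminal pairs are $(e^1_0,e^1_m)$, $(e^2_0,e^2_m)$, and $(v_{2,0},v_{4m,0})$.

No path can change columns at a vertex $y_{h,j}$, since neighbouring columns have different parities. So in any solution $P_3$ traverses all even columns. For each $i$, one of $P_1,P_2$ uses $b_i$, and the other traverses columns $4i-3$ and $4i-1$. Let $x_i$ be true if the latter path is $P_1$. For each $j$, the $4m$ columns have only $4m-1$ vertices $y_{h,j}$ at their disposal. So some column uses a direct arc, and clause $j$ is satisfied.

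Conversely, a satisfying assignment determines which path traverses each column. For each $j$, let one column use the direct arc of a true literal. Let the columns to its left use their right-hand vertex $y_{h,j}$, and those to its right their left-hand one. This gives a solution.
\end{proof}

The graphs in Theorem \ref{hard} exclude a fixed complete graph as a minor (Joret and Wood [10]). The vortex is essential. If the decomposition \eqref{struct} has no vortices, then the proof of Theorem \ref{main} only calls for disjoint paths on surfaces, and with [18] it takes polynomial time. The excluded minors for which vortices can be avoided were determined by Thilikos and Wiederrecht [19].

The statement one would like to have is Theorem \ref{main} with a polynomial bound, and it remains open. Some of our logarithms come from the recursion. The one for which we see no remedy is in Theorem \ref{deep}. There \eqref{branch} produces a binary tree of strands, and we contradict its existence only by counting vertices. In the plane without vortices, a depth depending only on $k$ suffices [1]. We do not know whether $t$ can be taken independent of $n$ when a vortex is present.

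\section*{References}
{\small
\begin{itemize}
\item[{[1]}] M. Cygan, D. Marx, M. Pilipczuk, M. Pilipczuk, The planar directed $k$-vertex-disjoint paths problem is fixed-parameter tractable, in: {\em Proceedings of the 54th IEEE Symposium on Foundations of Computer Science}, 2013, pp. 197--206.
\item[{[2]}] E.D. Demaine, M. Hajiaghayi, K. Kawarabayashi, Algorithmic graph minor theory: decomposition, approximation, and coloring, in: {\em Proceedings of the 46th IEEE Symposium on Foundations of Computer Science}, 2005, pp. 637--646.
\item[{[3]}] R. Diestel, K. Kawarabayashi, T. M\"uller, P. Wollan, On the excluded minor structure theorem for graphs of large tree-width, {\em Journal of Combinatorial Theory, Series B} 102 (2012) 1189--1210.
\item[{[4]}] G. Ding, A. Schrijver, P.D. Seymour, Disjoint paths in a planar graph --- a general theorem, {\em SIAM Journal on Discrete Mathematics} 5 (1992) 112--116.
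\item[{[5]}] S. Fortune, J. Hopcroft, J. Wyllie, The directed subgraph homeomorphism problem, {\em Theoretical Computer Science} 10 (1980) 111--121.
\item[{[6]}] H. Furstenberg, {\em Recurrence in Ergodic Theory and Combinatorial Number Theory}, Princeton University Press, Princeton, 1981.
\item[{[7]}] M. Grohe, K. Kawarabayashi, B. Reed, A simple algorithm for the graph minor decomposition --- logic meets structural graph theory, in: {\em Proceedings of the 24th ACM-SIAM Symposium on Discrete Algorithms}, 2013, pp. 414--431.
\item[{[8]}] G. Higman, Ordering by divisibility in abstract algebras, {\em Proceedings of the London Mathematical Society} (3) 2 (1952) 326--336.
\item[{[9]}] T. Johnson, N. Robertson, P.D. Seymour, R. Thomas, Directed tree-width, {\em Journal of Combinatorial Theory, Series B} 82 (2001) 138--154.
\item[{[10]}] G. Joret, D.R. Wood, Complete graph minors and the graph minor structure theorem, {\em Journal of Combinatorial Theory, Series B} 103 (2013) 61--74.
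\item[{[11]}] K. Kawarabayashi, P. Wollan, A shorter proof of the graph minor algorithm: the unique linkage theorem, in: {\em Proceedings of the 42nd ACM Symposium on Theory of Computing}, 2010, pp. 687--694.
\item[{[12]}] R.J. Lipton, R.E. Tarjan, A separator theorem for planar graphs, {\em SIAM Journal on Applied Mathematics} 36 (1979) 177--189.
\item[{[13]}] N. Robertson, P.D. Seymour, Graph minors. XIII. The disjoint paths problem, {\em Journal of Combinatorial Theory, Series B} 63 (1995) 65--110.
\item[{[14]}] N. Robertson, P.D. Seymour, Graph minors. XVI. Excluding a non-planar graph, {\em Journal of Combinatorial Theory, Series B} 89 (2003) 43--76.
\item[{[15]}] N. Robertson, P.D. Seymour, Graph minors. XXI. Graphs with unique linkages, {\em Journal of Combinatorial Theory, Series B} 99 (2009) 583--616.
\item[{[16]}] A. Schrijver, Finding $k$ disjoint paths in a directed planar graph, {\em SIAM Journal on Computing} 23 (1994) 780--788.
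\item[{[17]}] A. Schrijver, Free partially commutative groups, cohomology, and paths and circuits in directed graphs on surfaces, arXiv:1211.3566, 2012.
\item[{[18]}] A. Schrijver, Finding $k$ partially disjoint paths in a directed planar graph, arXiv:1504.00185, 2015.
\item[{[19]}] D.M. Thilikos, S. Wiederrecht, Killing a vortex, arXiv:2207.04923, 2022.
\end{itemize}
}

\end{document}
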